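\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\low}{low}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\pro}[2]{\langle #1,#2\rangle}
\newcommand{\0}{\mathbf{0}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\lmin}{\ell_{\min}}
\newcommand{\lmax}{\ell_{\max}}

\title[Ehrhart's inequality for arbitrary convex bodies]{Ehrhart's volume inequality for several lattice points and arbitrary barycenter}
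\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ehrhart's conjecture, proved in 2026 by complex analysis, bounds the volume of a convex body with a single interior lattice point located at its barycenter. We remove both restrictions. If the barycenter of $K\subseteq\R^n$ is a lattice point, then every closed half-space containing it contains at least $n!\vol(K)/(n+1)^n$ interior lattice points of $K$. This is sharp for every dimension and every number of points. The proof is elementary and takes about a page.

For an arbitrary barycenter we prove a sharp projective form of the inequality. It yields the optimal volume bound in terms of the displacement of the barycenter. The same method bounds the anticanonical degree of every Fano variety in terms of its greatest Ricci lower bound, with equality for infinitely many varieties in each dimension $n\ge2$.
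\end{abstract}

\maketitle

\section{Introduction}

A \emph{convex body} is a compact convex subset of $\R^n$ with nonempty interior. Van der Corput's extension \cite{vdC36} of Minkowski's first theorem can be stated as follows. If a convex body $K$ is symmetric about the origin, then every closed half-space containing the origin contains at least $\vol(K)/2^n$ interior lattice points of $K$. We call $K$ \emph{centered} if its barycenter is the origin $\0$. We write $\Delta_n=\conv(\0,e_1,\ldots,e_n)$ and $\1=(1,\ldots,1)$.

For centered bodies, the counterpart of Minkowski's theorem was conjectured by Ehrhart \cite{Ehr64} and proved in \cite[Chapter~8]{OAI26}.

\begin{theorem}[OpenAI '26]\label{ehrhart}
If $\0$ is the only interior lattice point of a centered convex body $K\subseteq\R^n$, then $\vol(K)\le (n+1)^n/n!$.
\end{theorem}

Liu \cite{Liu26} showed that only the unimodular copies of $(n+1)\Delta_n-\1$ give equality. Earlier, Berman and Berndtsson \cite{BB12} had proved the inequality for a class of polytopes including the reflexive ones, and Nill and Paffenholz \cite{NP14} had treated bodies contained in the dual of a lattice polytope, together with the equality case. When there are several lattice points, one can apply van der Corput's theorem to $K\cap(-K)$. By a result of Milman and Pajor \cite{MP00} this gives the constant $4^n$ in place of $2^n$, and \cite{CHMT24,KL25} lower it to $(4-c)^n$ for some $c>0$. Our first result gives the exact constant, which is of order $e^n/\sqrt n$.

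\begin{theorem}\label{halfspace}
Let $K\subseteq\R^n$ be a centered convex body. If some closed half-space containing $\0$ contains exactly $m$ interior lattice points of $K$, then
\[
\vol(K)\ \le\ m\,\frac{(n+1)^n}{n!}.
\]
\end{theorem}

This is sharp for all $n$ and $m$. Indeed, stretch $(n+1)\Delta_n-\1$ by the factor $m$ in the last coordinate. Its interior lattice points with $x_1+\cdots+x_{n-1}+x_n/m\le0$ are exactly the points $-je_n$ with $0\le j<m$.

Applying the theorem on both sides of a generic hyperplane through $\0$ gives the following.

\begin{corollary}\label{count}
Let $m$ be a positive integer. A centered convex body of volume greater than $m(n+1)^n/n!$ has at least $2m$ nonzero interior lattice points.
\end{corollary}

Theorem~\ref{ehrhart} is the convex counterpart of a degree bound for Fano varieties. By a \emph{Fano variety} we mean a normal complex projective variety $X$ with klt singularities and $-K_X$ ample. Let $\delta(X)$ be its stability threshold and put $R(X)=\min\{1,\delta(X)\}$. For smooth $X$ this is the greatest lower bound on the Ricci curvature \cite{BBJ21,CRZ19}. The inequality
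\begin{equation}\label{old}
(-K_X)^n\ \le\ \big((n+1)/R(X)\big)^n
\end{equation}
is due to Berman and Berndtsson \cite{BB12} in the toric case, to Fujita \cite{Fuj18} for $R(X)=1$, and to Blum and Jonsson \cite{BJ20} in general. It turns out that the correct exponent of $R(X)$ is $n-1$. For $0<R\le1$ put
\[
B_n(R)\ :=\ (n+1)^n\,\max\left\{1,\ \frac{1}{R^{n-1}(n+1-nR)}\right\}.
\]
This is strictly smaller than $((n+1)/R)^n$ whenever $R<1$.

\begin{theorem}\label{fano}
Every Fano variety $X$ of dimension $n\ge2$ satisfies
\[
(-K_X)^n\ \le\ B_n(R(X)).
\]
Equality holds for $\P^n$ and for the weighted projective spaces $\P(1,\ldots,1,a)$ with $a\ge4$.
\end{theorem}

The same function $B_n$ gives the optimal form of Ehrhart's inequality for an arbitrary barycenter (Theorem~\ref{barycenter}). Behind this is an inequality that needs no assumption on the barycenter or on the number of lattice points. For a convex body $K$ with $\0$ in its interior, let $K^*=\{y:\pro xy\ge-1\text{ for all }x\in K\}$. Let $s$ be the \emph{Santal\'o point} of $K^*$, that is, the unique interior point $y$ of $K^*$ minimizing
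\begin{equation}\label{santalo}
\vol\big((K^*-y)^*\big)\ =\ \int_K(1+\pro yx)^{-(n+1)}\,dx .
\end{equation}
Put $\ell(x)=1+\pro sx$, and let $\lmin>0$ and $\lmax\ge1$ be the extreme values of $\ell$ on $K$. The projective map $x\mapsto x/\ell(x)$ sends $K$ to the centered body $K^\natural:=(K^*-s)^*$. If $K$ is already centered, then $s=\0$ and $K^\natural=K$.

\begin{theorem}\label{main}
Let $K\subseteq\R^n$ be any convex body with $\0$ in its interior, and let $m$ be the number of its interior lattice points $a$ with $\pro sa\ge0$. Then
\[
\lmax\cdot\vol(K^\natural)\ \le\ m\,\frac{(n+1)^n}{n!}.
\]
\end{theorem}

Suppose $K$ is a simplex in which $\0$ has barycentric coordinates $\beta_0\le\cdots\le\beta_n$. Then $\ell$ takes the values $1/((n+1)\beta_i)$ at the vertices, and the theorem reads $n!\vol(K)\,\beta_1\cdots\beta_n\le m$. This is the classical bound for simplices, cf.\ \cite{Pik01}. For every choice of the $\beta_i$, equality holds for
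\begin{equation}\label{simplex}
\{x\in\R^n\,:\,x_1,\ldots,x_n\ge-1,\ \ \beta_1x_1+\cdots+\beta_nx_n\le\beta_0\},
\end{equation}
whose only interior lattice point is $\0$.

Several ingredients have earlier sources. Counting jets at a point goes back to \cite{Fuj18}. It is also used in \cite{OAI26}, together with a Monge--Amp\`ere equation and Berndtsson's positivity theorem. We replace these analytic tools by the nilpotency of an augmentation ideal in positive characteristic, as in Olson's theorem on zero-sum sequences \cite{Ols69} and Petrov's group ring form of the cap set argument \cite{Pet16}. The concluding use of Gr\"unbaum's inequality follows \cite{BB12,NP14}, where it is credited to Klartag. Passing to the Santal\'o point is the convex form of volume minimization \cite{MSY06,Li18}. For Fano cones, the estimate without the factor $\lmax$ belongs to the comparison of local volumes and minimal log discrepancies, for which see Han \cite{Han26}. Theorem~\ref{ehrhart} is not used in our proofs.

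\smallskip

\textbf{Organization of the paper:} Theorem~\ref{halfspace} is proved in Section~2 and Theorem~\ref{main} in Section~3. Section~4 deals with the invariant $R$, first for convex bodies and then for Fano varieties.

\section{Proof of Theorem~\ref{halfspace}}

Let $K\subseteq\R^n$ be a convex body with $\0$ in its interior, not necessarily centered, and let $u\in\R^n$. Order $\Z^n$ by comparing the values of $\pro u\cdot$ first and breaking ties lexicographically. This total order $\preceq$ is compatible with addition. Let $A$ be the set of interior lattice points $a$ of $K$ with $a\succeq\0$, and put $r=|A|$. Thus $\0\in A$, and $\pro ua\ge0$ for all $a\in A$.

We work with Laurent polynomials in $z_1,\ldots,z_n$ over the algebraic closure $\F$ of $\F_2$. Distinct monomials are linearly independent as functions on $(\F^*)^n$. Hence there are distinct points $p_1,\ldots,p_r\in(\F^*)^n$ such that
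\begin{equation}\label{points}
\text{no nonzero polynomial with exponents in $A$ vanishes at all of $p_1,\ldots,p_r$.}
\end{equation}
For $g\ne0$, let $\low(g)$ be the $\preceq$-smallest exponent of $g$, and let $\ord(g)$ be the least of its orders of vanishing at $p_1,\ldots,p_r$. Then
\[
\low(gg')=\low(g)+\low(g'),\qquad \ord(gg')\ge\ord(g)+\ord(g').
\]
For a positive integer $h$, let $V_h$ be the space of polynomials with exponents in $hK$. For $a\in hK\cap\Z^n$ define
\[
G_h(a)\ :=\ \max\{\ord(g)\,:\,0\ne g\in V_h,\ \low(g)=a\}.
\]
The maximum exists because $V_h$ is finite-dimensional.

\begin{lemma}\label{key}
Let $w_a\ge0$ be real numbers indexed by $hK\cap\Z^n$ with $\sum_aw_aa=\0$. Then
\[
\sum_aw_aG_h(a)\ \le\ nh\sum_aw_a .
\]
\end{lemma}

\begin{proof}
The admissible vectors $(w_a)$ form a rational polyhedral cone, so we may assume that the $w_a$ are integers. Put $D=h\sum w_a$, and suppose that $E:=\sum w_aG_h(a)>nD$. Choose polynomials $g_a$ attaining $G_h(a)$ and let $f=\prod g_a^{w_a}$. Then $f\in V_D$, $\low(f)=\0$ and $\ord(f)\ge E$.

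Let $q$ be a power of $2$ such that all coordinates of the $p_i$ lie in $\F_q$. There are arbitrarily large such $q$. Put $t=\lfloor(q-1)/D\rfloor$ and $g=f^t$. For large $q$ we have
\[
g\in V_{q-1},\qquad \low(g)=\0,\qquad \ord(g)\ge tE>n(q-1).
\]
Consider the linear map
\[
T\Big(\sum_ac_az^a\Big)\ :=\ \sum_{b\in\Z^n}c_{qb}\,z^b .
\]
Each exponent $b$ of $T(g)$ lies in $\frac{q-1}{q}K$ and satisfies $b\succeq\0$, so it lies in $A$. Moreover $T(g)\neq0$, since $g$ has a nonzero constant term.

Let $p=(\pi_1,\ldots,\pi_n)$ be one of the points $p_i$. Every monomial of degree greater than $n(q-1)$ in $n$ variables is divisible by the $q$-th power of some variable. Therefore $g$ lies in the ideal generated by the polynomials $(z_j-\pi_j)^q=z_j^q-\pi_j$. For every Laurent polynomial $g'$ we have
\[
T\big((z_j^q-\pi_j)g'\big)=(z_j-\pi_j)\,T(g').
\]
Hence $T(g)$ vanishes at $p$. This contradicts \eqref{points}.
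\end{proof}

\begin{prop}\label{depth}
There is a closed half-space $H$ with $\0$ on its boundary such that $\vol(K\cap H)\le r\,n^n/n!$.
\end{prop}

\begin{proof}
Split $hK\cap\Z^n$ into $S_h=\{a:G_h(a)\le nh\}$ and its complement $S_h'$. Requiring $\ord(g)>nh$ imposes at most $r\binom{nh+n}{n}$ linear conditions on $g$. No nonzero $g$ with exponents in $S_h$ satisfies them, because $\low(g)$ would then lie in $S_h'$. Thus
\[
|S_h|\ \le\ r\binom{nh+n}{n}.
\]
By Lemma~\ref{key}, the origin is not in the convex hull of $S_h'$. So there is a unit vector $v_h$ such that every $a\in hK\cap\Z^n$ with $\pro{v_h}a\ge0$ belongs to $S_h$.

Pass to a subsequence along which $v_h\to v$. Let $C\subseteq K$ be a convex body on which $\pro v\cdot$ is positive. For large $h$ in the subsequence we have $hC\cap\Z^n\subseteq S_h$. Dividing by $h^n$ gives $\vol(C)\le rn^n/n!$. Hence $H=\{x:\pro vx\ge0\}$ has the required property.
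\end{proof}

Now let $K$ be centered. Choose $u\ne\0$ such that $\{x:\pro ux\ge0\}$ is contained in the half-space given in Theorem~\ref{halfspace}. Then $r\le m$. Gr\"unbaum's inequality \cite{Gru60} says that a closed half-space containing the barycenter of $K$ contains at least the fraction $(n/(n+1))^n$ of its volume. Applied to the half-space $H$ of Proposition~\ref{depth}, it gives
\[
\Big(\frac n{n+1}\Big)^n\vol(K)\ \le\ \vol(K\cap H)\ \le\ m\,\frac{n^n}{n!},
\]
and the theorem follows. \qed

\begin{remark}
Unlike Theorem~\ref{halfspace}, Corollary~\ref{count} need not be optimal for $m\ge2$. For $n\ge2$, the prism $(n\Delta_{n-1}-\1)\times[-m,m]$ has $2m-2$ nonzero interior lattice points and volume $2m\,n^n/n!$. So the threshold in the corollary exceeds the optimal one by a factor less than $e/2$. We do not determine this factor.
\end{remark}

\section{Proof of Theorem~\ref{main}}

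We begin with a counting lemma that will also be used for Fano varieties. Let $\N=\{0,1,\ldots\}$ and $J=\{1,\ldots,r\}\times\N^n$. For $\iota=(i,\alpha)\in J$ write $|\iota|=\alpha_1+\cdots+\alpha_n$.

\begin{lemma}\label{entropy}
Let $\Omega$ be a countable set with maps $L:\Omega\to(0,\infty)$ and $\iota:\Omega\to J$, and let $\gamma,c>0$. Assume that
\begin{enumerate}
\item $|\{\omega:L(\omega)\le t\}|=(\gamma+o(1))\,t^{n+1}/(n+1)!$ as $t\to\infty$;
\item $|L(\omega)-L(\omega')|\ge c$ whenever $\omega\ne\omega'$ and $\iota(\omega)=\iota(\omega')$.
\end{enumerate}
Then $\Theta(\varepsilon):=\sum_\omega|\iota(\omega)|\,e^{-\varepsilon L(\omega)}$ satisfies
\[
\liminf_{\varepsilon\to0^+}\ \varepsilon^{n+2}\,\Theta(\varepsilon)\ \ge\ n\gamma\,(c\gamma/r)^{1/n}.
\]
\end{lemma}

\begin{proof}
Give $\omega$ the probability $e^{-\varepsilon L(\omega)}/Z$, where $Z=\sum_\omega e^{-\varepsilon L(\omega)}$. By (1) and partial summation, $Z=(\gamma+o(1))\varepsilon^{-(n+1)}$ and $\varepsilon\,\E L\to n+1$. The Shannon entropy of $\omega$ is therefore
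\begin{equation}\label{ent1}
\log Z+\varepsilon\,\E L\ =\ \log(\gamma\varepsilon^{-(n+1)})+n+1+o(1).
\end{equation}

Let $j(\omega)$ be the number of $\omega'$ with $\iota(\omega')=\iota(\omega)$ and $L(\omega')<L(\omega)$. By (2), the pair $(\iota,j)$ determines $\omega$, and $\Pr(j\ge k+1)\le e^{-c\varepsilon}\Pr(j\ge k)$ for all $k\in\N$. Hence $\E j\le1/(c\varepsilon)$.

Among distributions on $\N$ with mean $\mu$, the geometric one has the largest entropy, and this is at most $1+\log(1+\mu)$. By subadditivity of entropy and concavity of the logarithm, \eqref{ent1} is at most
\[
\log r+n+n\log\Big(1+\frac{\E|\iota|}{n}\Big)+1+\log\Big(1+\frac1{c\varepsilon}\Big).
\]
Comparing the two expressions gives $\liminf\varepsilon\,\E|\iota|\ge n(c\gamma/r)^{1/n}$. The claim follows since $\Theta=Z\,\E|\iota|$.
\end{proof}

Let $K$ be as in Theorem~\ref{main}, and put $W=\vol(K^\natural)=\int_K\ell^{-(n+1)}$. The gradient of \eqref{santalo} vanishes at $s$. Hence
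\begin{equation}\label{balance}
\int_Kx\,\ell(x)^{-(n+2)}\,dx=\0\qquad\text{and}\qquad\int_K\ell^{-(n+2)}=W.
\end{equation}
We use the notation of Section~2 with $u=s$, so that $r\le m$.

\smallskip

\emph{An upper bound.} Put
\[
P_h\ :=\ h^{-(n+1)}\sum_{a\in hK\cap\Z^n}\ell(a/h)^{-(n+2)}\,G_h(a).
\]
By \eqref{balance}, the weights $w_a=h^{-n}\ell(a/h)^{-(n+2)}$ satisfy $\sum w_a\to W$ and $\sum w_a\,a/h\to\0$. For large $h$, the convex hull of the points $a/h$ contains a fixed ball around $\0$. So we can achieve $\sum w_aa=\0$ by adding nonnegative weights of total size $o(1)$. As $G_h\ge0$, Lemma~\ref{key} gives
\begin{equation}\label{upper}
\limsup_{h\to\infty}P_h\ \le\ nW.
\end{equation}

\emph{A lower bound.} Order $J$ by $|\iota|$ first and lexicographically afterwards. For $g\ne0$, let $\iota(g)$ be the first $(i,\alpha)\in J$ such that $(z-p_i)^\alpha$ occurs in the Taylor expansion of $g$ at $p_i$. Then $|\iota(g)|=\ord(g)$. Multiplying $g$ by a monomial rescales its lowest-order part at each $p_i$, so it does not change $\iota(g)$.

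For $a\in hK\cap\Z^n$, choose $g_{h,a}\in V_h$ with $\low(g_{h,a})=a$ such that $\iota(h,a):=\iota(g_{h,a})$ is as large as possible. Then $|\iota(h,a)|=G_h(a)$. For fixed $h$, the indices $\iota(h,a)$ are distinct. Indeed, if $a\prec a'$ had the same index, then subtracting a multiple of $g_{h,a'}$ from $g_{h,a}$ would raise $\iota$ and preserve $\low$.

The $g_{h,a}$ thus form a basis of $V_h$ on which both $\low$ and $\iota$ are injective. For a nonzero linear combination, both $\low$ and $\iota$ equal their minimum over the basis elements that occur. Consequently,
\begin{equation}\label{basis}
\text{for each $0\ne g\in V_h$ there is $a\succeq\low(g)$ with $\iota(h,a)=\iota(g)$.}
\end{equation}

Fix $0<M<\lmax$. Choose a positive integer $d$ and $b\in dK\cap\Z^n$ with $\ell(b/d)\ge M$. Let
\[
\Omega=\{(h,a)\,:\,h\in\{d,2d,\ldots\},\ a\in hK\cap\Z^n\},\qquad L(h,a)=h+\pro sa=h\,\ell(a/h).
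\]
The set $\{(h,x):h\ge0,\ x\in hK,\ h+\pro sx\le1\}$ is a convex body of volume $W/(n+1)$. So condition (1) of Lemma~\ref{entropy} holds with $\gamma=n!\,W/d$.

To check condition (2), apply \eqref{basis} to $z^bg_{h,a}\in V_{h+d}$. We obtain $a'\succeq a+b$ with $\iota(h+d,a')=\iota(h,a)$. Since $\preceq$ compares $\pro s\cdot$ first,
\[
L(h+d,a')\ \ge\ L(h,a)+dM.
\]
Each index occurs at most once for each $h$. Therefore (2) holds with $c=dM$, and the lemma yields
\begin{equation}\label{lower}
\liminf_{\varepsilon\to0^+}\varepsilon^{n+2}\Theta(\varepsilon)\ \ge\ n\gamma\,(n!\,WM/r)^{1/n}.
\end{equation}

\emph{Comparison.} For $\sigma>0$ we have
\begin{align*}
\sigma\int_0^\infty\Theta(\varepsilon)\,\varepsilon^{n+1+\sigma}\,d\varepsilon
&=\sigma\,\Gamma(n+2+\sigma)\sum_{(h,a)\in\Omega}G_h(a)\,L(h,a)^{-(n+2+\sigma)}\\
&\le\Gamma(n+2+\sigma)\,\lmin^{-\sigma}\cdot\sigma\sum_{h=d,2d,\ldots}P_h\,h^{-1-\sigma}.
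\end{align*}
Let $\sigma\to0$. The lower limit of the left side is at least the right side of \eqref{lower}. By \eqref{upper}, the upper limit of the last expression is at most $(n+1)!\,nW/d=n(n+1)\gamma$. Hence $n!\,WM\le r(n+1)^n$. Letting $M\to\lmax$ finishes the proof. \qed

\section{Arbitrary barycenters and the Ricci lower bound}

The following invariant is due to Li \cite{Li11}. If $K$ is the anticanonical polytope of a toric Fano variety $X$, then it equals $R(X)$; see \cite{Li11,BJ20}.

\begin{definition}
Let $K$ be a convex body with $\0$ in its interior and with barycenter $b_K$. Then $R(K)$ is the largest $R\in(0,1]$ such that $\0\in R\,b_K+(1-R)K$.
\end{definition}

X.~Wang proposed the bound $n!\vol(K)\le((n+1)/R(K))^n$ for bodies whose only interior lattice point is $\0$. By \cite[Proposition~3.4]{NP14} it is equivalent to Ehrhart's conjecture, and it is attained only when $R(K)=1$. The optimal bound is as follows.

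\begin{theorem}\label{barycenter}
Let $n\ge2$ and $0<R\le1$. Among all convex bodies $K\subseteq\R^n$ with $\0$ as their only interior lattice point and with $R(K)\ge R$, the maximum of $n!\vol(K)$ is $B_n(R)$.
\end{theorem}

For the coefficient of asymmetry in place of $1/R$, the analogous drop of the exponent from $n$ to $n-1$ is due to Sawyer \cite{Saw54}. We deduce the theorem from Theorem~\ref{main} by a one-dimensional comparison with a pyramid. For $\mu\ge1$ put
\[
\Phi(\mu)=\frac{\mu^n}{(n+1)\mu-n},
\]
so that $B_n(R)=(n+1)^n\max\{1,\Phi(1/R)\}$.

\begin{lemma}\label{pyramid}
Let $n\ge2$, and let $\ell$ be a positive nonconstant affine function on a convex body $K\subseteq\R^n$, with extreme values $\lmin,\lmax$ and mean value $\bar\ell$. Suppose that
\[
\int_K\ell^{-(n+1)}=\int_K\ell^{-(n+2)}=:W,
\]
and let $0<R\le1$ satisfy $R(\bar\ell-\lmin)\le1-\lmin$. Then
\[
\vol(K)\ \le\ \lmax\,W\max\{1,\Phi(1/R)\}.
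\]
\end{lemma}

\begin{proof}
Under the probability measure $\ell^{-(n+2)}dx/W$, the function $\ell$ has mean $1$. Hence $\lmin<1$, and Jensen's inequality gives $\vol(K)>W$. Choose $\mu>1$ with $\mu\Phi(\mu)=\vol(K)/W$. Define $\lambda\in(0,1)$ by $1/\lambda+n/\mu=n+1$. Then $\lambda\mu^n=\mu\Phi(\mu)$.

Let $f$ be the density of the image of Lebesgue measure on $K$ under $\ell$. By the Brunn--Minkowski inequality, $f^{1/(n-1)}$ is concave on $[\lmin,\lmax]$. Let $f_0$ be the multiple of $(t-\lambda)^{n-1}$ on $[\lambda,\mu]$ with total mass $\vol(K)$, extended by zero. The means of $t^{-(n+1)}$, $t^{-(n+2)}$ and $t$ with respect to $f_0$ are
\[
\frac1{\lambda\mu^n},\qquad\frac{1/\lambda+n/\mu}{(n+1)\lambda\mu^n}=\frac1{\lambda\mu^n},\qquad\frac{\lambda+n\mu}{n+1}=1+(\mu-1)(1-\lambda).
\]
In particular, $f-f_0$ is orthogonal to $1$, $t^{-(n+1)}$ and $t^{-(n+2)}$. We claim that
\begin{equation}\label{claim}
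\lmax\ge\mu,\qquad\lmin\ge\lambda,\qquad\bar\ell\ge1+(\mu-1)(1-\lambda).
\end{equation}

This is clear if $f=f_0$ almost everywhere. Otherwise $f-f_0$ changes sign at least three times. For if not, then by Descartes' rule of signs some nonzero combination of the three functions above would change sign at exactly the same places, contradicting orthogonality.

On $(0,\mu)$ the set $\{f>f_0\}$ is an interval, because there we compare a concave function on $[\lmin,\lmax]$ with a nonnegative convex one after taking $(n-1)$-th roots. On $(\mu,\infty)$ we have $f\ge f_0$. The sign pattern of $f-f_0$ must therefore be $-,+,-,+$. Its last sign forces $\lmax>\mu$, and its first sign forces $\lmin\ge\lambda$.

Choose $e(t)=t+c_0+c_1t^{-(n+1)}+c_2t^{-(n+2)}$ vanishing at the three sign changes. By Descartes' rule these zeros are simple and $e$ has no other positive zeros. Since $e>0$ for large $t$, we get $e\,(f-f_0)\ge0$. Thus $\int t\,(f-f_0)\,dt\ge0$, which completes the proof of \eqref{claim}.

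From \eqref{claim} we obtain
\[
\frac1R\ \ge\ 1+\frac{\bar\ell-1}{1-\lmin}\ \ge\ \mu .
\]
On $[1,\infty)$ the function $\Phi$ first decreases and then increases, and $\Phi(1)=1$. Therefore
\[
\vol(K)=\mu\,W\,\Phi(\mu)\le\lmax\,W\max\{1,\Phi(1/R)\}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{barycenter}]
If $s=\0$, then $K=K^\natural$ and Theorem~\ref{main} gives $n!\vol(K)\le(n+1)^n$. Otherwise, evaluate $\ell$ on the relation $\0\in R(K)b_K+(1-R(K))K$. This gives $R(\bar\ell-\lmin)\le1-\lmin$. By \eqref{balance}, Lemma~\ref{pyramid} applies, and $n!\,\lmax W\le(n+1)^n$ by Theorem~\ref{main}. This proves the upper bound.

The value $(n+1)^n$ is attained by $(n+1)\Delta_n-\1$. The simplex \eqref{simplex} with $\beta_0=\cdots=\beta_{n-1}=R/(n+1)$ and $\beta_n=1-nR/(n+1)$ has invariant $R$, and its volume is $(n+1)^n\Phi(1/R)/n!$.
\end{proof}

For Fano varieties, the Santal\'o point is replaced by the valuation minimizing the normalized volume \cite{Li18} on an anticanonical cone. Write $A_Y$ for the log discrepancy of a valuation on $Y$. A basis $(g_i)$ is \emph{compatible} with a valuation $v$ if $v(\sum c_ig_i)=\min\{v(g_i):c_i\ne0\}$ always holds. We use the following results for an affine klt singularity $o\in Y$ of dimension $n+1$.
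\begin{enumerate}
\item[(a)] Among valuations centered at $o$ with $A_Y(v)=1$, there is a minimizer $v$ of $\vol(v)$ \cite{Blu18}. It is quasi-monomial \cite{Xu20} and unique \cite{XZ21}, hence invariant under automorphisms of $(Y,o)$.
\item[(b)] This minimizer is K-semistable \cite[Section~3]{XZ21}. In particular, let $v'$ be centered at $o$ with $A_Y(v')<\infty$, and let $(g_i)$ be a basis of the coordinate ring compatible with $v$ and $v'$. Then
\[
\limsup_{t\to\infty}\ \frac{\sum_{v(g_i)<t}v'(g_i)}{\sum_{v(g_i)<t}v(g_i)}\ \le\ A_Y(v').
\]
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{fano}]
Let $dK_X$ be Cartier, put $V_h=H^0(X,-hK_X)$, and let $Y=\operatorname{Spec}\bigoplus_{h\in d\N}V_h$. This is a klt cone. A $\mathbb C^*$-invariant valuation centered at its vertex is given on $V_h$ by $g\mapsto\tau h+w(g)$, where $\tau>0$ and $w$ is a possibly trivial valuation on $X$. Its log discrepancy is $\tau+A_X(w)$; cf.\ \cite{Li17}. By (a), the minimizer $v$ has this form with $w$ quasi-monomial and $\tau+A_X(w)=1$. Replacing $d$ by a multiple rescales the volumes of all invariant valuations by a common factor. So $\tau$ and $w$ do not depend on $d$.

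On a log resolution, choose local coordinates at a closed point in which $w$ is monomial. Order exponents by their $w$-weight first and lexicographically afterwards. Let $K$ be the resulting Newton--Okounkov body of $-K_X$ \cite{KK12}, so that $n!\vol(K)=(-K_X)^n$. Since $w(g)$ is a linear function of the leading exponent of $g$, there is an affine function $\ell$ on $K$ with the following property. The numbers $v(g)/h$, for $g$ in a compatible basis of $V_h$, are asymptotically distributed like the values of $\ell$ on $K$. We have $\lmin=\tau$ and $\lmax=\sup v(g)/h$. Put $W=\int_K\ell^{-(n+1)}$.

For $\theta$ near $1$, the pair $(1-\theta A_X(w),\theta w)$ defines a valuation of log discrepancy $1$. Its volume is
\[
\frac{n!}{d}\int_K\big(1+\theta(\ell-1)\big)^{-(n+1)}.
\]
This is minimal at $\theta=1$, so $\int_K\ell^{-(n+2)}=W$. If $w$ is nontrivial, the definition of $\delta(X)$ in \cite{BJ20} gives
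\[
R(X)\ \le\ \delta(X)\ \le\ \frac{A_X(w)}{S(w)}\ =\ \frac{1-\lmin}{\bar\ell-\lmin},
\]
where $S(w)$ is the expected order of vanishing. Thus Lemma~\ref{pyramid} applies. If $w$ is trivial, then $\ell=1$ and $\vol(K)=\lmax W$. In both cases it remains to prove
\begin{equation}\label{cone}
n!\,\lmax W\ \le\ (n+1)^n .
\end{equation}

Fix $0<M<\lmax$. After replacing $d$ by a multiple, there is $0\ne f\in V_d$ with $v(f)\ge dM$. Choose a smooth point $x\in X$ with $f(x)\ne0$. Using local coordinates at $x$, define $\iota(g)\in\N^n$ for nonzero sections as in Section~3, with $r=1$. Then $|\iota(g)|=\ord_x(g)$ and $\iota(fg)=\iota(g)$.

Any two filtrations of a finite-dimensional space have a common adapted basis. So each $V_h$ has a basis that is compatible with $v$ and on which $\iota$ is injective. Let $\Omega$ be the union of these bases over $h=d,2d,\ldots$, and let $L(g)=v(g)$. Condition (1) of Lemma~\ref{entropy} holds with $\gamma=n!\,W/d$. If $g\in\Omega\cap V_h$, then the expansion of $fg$ in the basis of $V_{h+d}$ contains an element $g'$ with $\iota(g')=\iota(g)$. Compatibility gives $v(g')\ge v(fg)\ge v(g)+dM$. So condition (2) holds with $c=dM$.

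Apply (b) to the invariant valuation $v'=h+N\ord_x$, whose log discrepancy is $1+Nn$, and let $N\to\infty$. We obtain
\[
\sum_{L(g)<t}|\iota(g)|\ \le\ (n+o(1))\sum_{L(g)<t}L(g)\qquad(t\to\infty).
\]
By partial summation, $\limsup_{\varepsilon\to0^+}\varepsilon^{n+2}\Theta(\varepsilon)\le n(n+1)\gamma$. Lemma~\ref{entropy} now gives $n!\,WM=c\gamma\le(n+1)^n$, which proves \eqref{cone}.

Finally, the anticanonical polytope of $\P(1,\ldots,1,a)$ is the simplex \eqref{simplex} with $\beta=(1,\ldots,1,a)/(n+a)$. Hence $R=(n+1)/(n+a)$, and the degree is $(n+a)^n/a=(n+1)^n\Phi(1/R)$. This equals $B_n(R)$ for $a=1$. It also does for $a\ge4$, where the degree is at least $(n+1)^n$.
\end{proof}

Up to a constant factor, Theorem~\ref{fano} is sharp even for smooth toric varieties with $R(X)$ bounded away from $1$. The bundle $X_n=\P(\mathcal O\oplus\mathcal O(n-1))$ over $\P^{n-1}$ has degree $((2n-1)^n-1)/(n-1)$, and $1/R(X_n)=2-2/n+O(n^{-2})$. The ratio of its degree to $B_n(R(X_n))$ therefore tends to $e^{-1/2}$, whereas \eqref{old} overestimates the degree by a factor of order $n$.

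\begin{thebibliography}{CHMT24}

\bibitem[BB12]{BB12} R.~Berman and B.~Berndtsson, \emph{The volume of K\"ahler--Einstein Fano varieties and convex bodies}, preprint 2012; J. Reine Angew. Math. \textbf{723} (2017).

\bibitem[BBJ21]{BBJ21} R.~Berman, S.~Boucksom and M.~Jonsson, \emph{A variational approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[Blu18]{Blu18} H.~Blum, \emph{Existence of valuations with smallest normalized volume}, Compos. Math. \textbf{154} (2018).

\bibitem[BJ20]{BJ20} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem[CHMT24]{CHMT24} M.~Campos, P.~van Hintum, R.~Morris and M.~Tiba, \emph{Towards Hadwiger's conjecture via Bourgain slicing}, Int. Math. Res. Not. (2024).

\bibitem[CRZ19]{CRZ19} I.~Cheltsov, Y.~Rubinstein and K.~Zhang, \emph{Basis log canonical thresholds, local intersection estimates, and asymptotically log del Pezzo surfaces}, Selecta Math. \textbf{25} (2019).

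\bibitem[vdC36]{vdC36} J.~G. van der Corput, \emph{Verallgemeinerung einer Mordellschen Beweismethode in der Geometrie der Zahlen II}, Acta Arith. \textbf{2} (1936).

\bibitem[Ehr64]{Ehr64} E.~Ehrhart, \emph{Une g\'en\'eralisation probable du th\'eor\`eme fondamental de Minkowski}, C. R. Acad. Sci. Paris \textbf{258} (1964).

\bibitem[Fuj18]{Fuj18} K.~Fujita, \emph{Optimal bounds for the volumes of K\"ahler--Einstein Fano manifolds}, Amer. J. Math. \textbf{140} (2018).

\bibitem[Gr\"u60]{Gru60} B.~Gr\"unbaum, \emph{Partitions of mass-distributions and of convex bodies by hyperplanes}, Pacific J. Math. \textbf{10} (1960).

\bibitem[Han26]{Han26} J.~Han, \emph{A sharp inequality between local volumes and minimal log discrepancies}, arXiv:2608.16726.

\bibitem[KK12]{KK12} K.~Kaveh and A.~Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. \textbf{176} (2012).

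\bibitem[KL25]{KL25} B.~Klartag and J.~Lehec, \emph{Affirmative resolution of Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. \textbf{35} (2025).

\bibitem[Li11]{Li11} C.~Li, \emph{Greatest lower bounds on Ricci curvature for toric Fano manifolds}, Adv. Math. \textbf{226} (2011).

\bibitem[Li17]{Li17} C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. \textbf{166} (2017).

\bibitem[Li18]{Li18} C.~Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. \textbf{289} (2018).

\bibitem[Liu26]{Liu26} J.~Liu, \emph{The equality case of Ehrhart's volume conjecture}, arXiv:2608.01040.

\bibitem[MSY06]{MSY06} D.~Martelli, J.~Sparks and S.-T. Yau, \emph{The geometric dual of $a$-maximisation for toric Sasaki--Einstein manifolds}, Comm. Math. Phys. \textbf{268} (2006).

\bibitem[MP00]{MP00} V.~Milman and A.~Pajor, \emph{Entropy and asymptotic geometry of non-symmetric convex bodies}, Adv. Math. \textbf{152} (2000).

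\bibitem[NP14]{NP14} B.~Nill and A.~Paffenholz, \emph{On the equality case in Ehrhart's volume conjecture}, Adv. Geom. \textbf{14} (2014), 579--586.

\bibitem[Ols69]{Ols69} J.~E. Olson, \emph{A combinatorial problem on finite abelian groups I}, J. Number Theory \textbf{1} (1969).

\bibitem[OAI26]{OAI26} OpenAI, \emph{Ten advances in mathematics and theoretical computer science}, 2026.

\bibitem[Pet16]{Pet16} F.~Petrov, \emph{Combinatorial results implied by many zero divisors in a group ring}, preprint, 2016.

\bibitem[Pik01]{Pik01} O.~Pikhurko, \emph{Lattice points in lattice polytopes}, Mathematika \textbf{48} (2001).

\bibitem[Saw54]{Saw54} D.~B. Sawyer, \emph{The lattice determinants of asymmetrical convex regions}, J. London Math. Soc. \textbf{29} (1954).

\bibitem[Xu20]{Xu20} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. \textbf{191} (2020).

\bibitem[XZ21]{XZ21} C.~Xu and Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021).

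\end{thebibliography}

\end{document}
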